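\documentclass[11pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\def\CC{\mathbb C}\def\PP{\mathbb P}\def\ZZ{\mathbb Z}\def\NN{\mathbb N}
\def\cO{\mathcal O}\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cT{\mathcal T}
\def\cF{\mathcal F}\def\cW{\mathcal W}\def\cK{\mathcal K}\def\cI{\mathcal I}
\def\cH{\mathcal H}\def\fsl{\mathfrak{sl}}\def\bc{\mathbf c}
\def\qgr{{\sf qgr}}\def\gr{{\sf gr}}
\def\Projnc{\operatorname{Proj}_{nc}}
\def\Hom{\operatorname{Hom}}\def\Ext{\operatorname{Ext}}
\def\sExt{\mathcal{E}xt}\def\Hilb{\operatorname{Hilb}}
\def\coker{\operatorname{coker}}\def\DT{\operatorname{DT}}
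\def\Tv{T^{\rm vir}}\def\op{{\rm op}}

\title{Twenty Fat Points of Every Multiplicity in Non-commutative Analogues of $\PP^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Van den Bergh showed that a quantum $\PP^3$ with a finite point scheme has twenty points, counted with multiplicity. We prove that the same number governs the fat points of every multiplicity. For every quantum $\PP^3$, $A$, the Hilbert scheme of $m$ points in $\Projnc(A)$ is cut out by a section of a vector bundle on a smooth projective variety that does not depend on $A$, and the generating series of its virtual degrees is $\prod_{m\ge1}(1-(-z)^m)^{20m}$. It follows that $A$ has exactly twenty fat points of multiplicity $m$ unless $m$ is a sum of multiplicities of fat points that occur in non-split extensions. For homogenized quantum $\fsl(2,\CC)$, the irreducible representations of $U_q(\fsl_2)$ account for two of the twenty.
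\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper counts the fat points in an arbitrary non-commutative analogue of $\PP^3$. We work over $\CC$.

\subsection{Quantum $\PP^3$'s and their fat points}
A {\sf quantum $\PP^3$} is a noetherian Koszul algebra $A$ that has Hilbert series $(1-t)^{-4}$, is Auslander regular, and is Cohen-Macaulay with respect to GK-dimension. The coherent sheaves on $\Projnc(A)$ are the objects of $\qgr(A)$, the category of finitely generated graded left $A$-modules modulo the finite dimensional ones.

A {\sf fat point} is a simple object $F$ of $\qgr(A)$ whose Hilbert polynomial is constant. That constant is its {\sf multiplicity}, $e(F)$. We regard ordinary points as fat points of multiplicity one.

\subsubsection{}
Fat points are the projective counterpart of finite dimensional irreducible representations. Chirvasitu, Smith and Wong \cite{CSW} studied a quantum $\PP^3$ that has $U_q(\fsl_2)$ as an affine piece, and showed that the irreducible $U_q(\fsl_2)$-modules give two fat points of each multiplicity. For a 4-dimensional Sklyanin algebra at a point of infinite order, Smith and Staniszkis \cite{SS93} found four of each multiplicity off the elliptic curve. Both results rest on explicit knowledge of the algebra.

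\subsubsection{}
In multiplicity one there is a general theorem. Van den Bergh \cite{VdB88} observed that the relations of $A$ cut out a subscheme of $\PP^3\times\PP^3$ by six equations of bidegree $(1,1)$. When it is finite, it therefore has length $\binom63=20$; see \cite{Van}. We show that this is the first case of a theorem that holds in all multiplicities.

\subsection{Twenty fat points}
Let $\Hilb^m$ be the Hilbert scheme of quotients of the structure sheaf of $\Projnc(A)$ having Hilbert polynomial $m$. Call a fat point $F$ {\sf solitary} if $\Ext^1(F,F')=\Ext^1(F',F)=0$ for every fat point $F'$, including $F'=F$. The fat points coming from $U_q(\fsl_2)$ are solitary, by complete reducibility.

\begin{theorem}\label{thm.virtual}
Let $A$ be any quantum $\PP^3$.
\begin{enumerate}
\item For each $m\ge1$, $\Hilb^m$ is the zero scheme of a section of a vector bundle of rank $8m^2-2m$ on a smooth projective variety $X_m$ of dimension $8m^2-2m$. The variety $X_m$ does not depend on $A$.
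\item If $\DT_m$ is the degree of the top Chern class of that bundle, then
$$
1+\sum_{m\ge1}\DT_m z^m\;=\;\prod_{m\ge1}\big(1-(-z)^m\big)^{20m}\;=\;1+20z+150z^2+400z^3+\cdots.
$$
\item Each solitary fat point of multiplicity $m$ contributes a factor $(1-(-z)^m)^m$ to this series, in the sense of Proposition \ref{prop.factor}.
\end{enumerate}
\end{theorem}

Thus every quantum $\PP^3$ has, virtually, twenty fat points of each multiplicity. For $m=1$ we have $X_1=\PP^3\times\PP^3$ and the bundle is $\cO(1,1)^{\oplus6}$. The virtual count is an actual count in the following situation.

\begin{theorem}\label{thm.twenty}
Let $A$ be any quantum $\PP^3$, and let $\Sigma\subseteq\NN$ be the additive monoid generated by the multiplicities of the fat points that are not solitary. For every positive integer $m\notin\Sigma$, $A$ has exactly twenty fat points of multiplicity $m$.
\end{theorem}

Some condition on $m$ is necessary, as the polynomial ring shows. We do not know an algebra with $\Sigma=\{0\}$, but there are algebras to which Theorem \ref{thm.twenty} applies for every odd $m$. Table \ref{table} shows how the number twenty is shared out in the examples of \S\ref{sec.examples}.

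\begin{table}[htp]
\begin{tabular}{|c|c|c|}
\hline
Algebra & Solitary fat points of multiplicity $m$ & The rest\\ \hline
Polynomial ring & $0$ & $20$\\ \hline
Homogenized $U_q(\fsl_2)$ & $2$ in the affine piece & $18$\\ \hline
Very general Sklyanin algebra & $4$ & $16$\\ \hline
Its exotic twist, $m$ odd & $20$ & $0$\\ \hline
\end{tabular}
\medskip
\caption{Twenty in each multiplicity}\label{table}
\end{table}

\subsection{The method}
When $m>1$, the equations that the relations of $A$ impose on $m\times m$ matrices have syzygies, so a direct count fails. We do not know that $A$ is a deformation of the polynomial ring, so deformation invariance is not available either. Instead we choose a moduli space of quiver representations on which the syzygies are \emph{everywhere} independent. The equations then form a section of a vector bundle whose Chern classes do not depend on $A$, and the answer can be read off from the commutative case.

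The independence of the syzygies comes from a statement about linear maps, Theorem \ref{thm.expand}. We deduce it from Bogomolov's inequality for $\Projnc(A)$.

\subsection{Earlier work}
The count in multiplicity one is developed in \cite{VVW,SV99}, and is extended to point modules over the non-Koszul regular algebras of dimension four in \cite{CK}. The number $\DT_m$ is a Donaldson-Thomas invariant. For commutative $\PP^3$ it was computed by Maulik, Nekrasov, Okounkov and Pandharipande \cite{MNOP}, and we use their result. Such invariants have been studied for some affine non-commutative Calabi-Yau threefolds \cite{CMPS}, and for the quantum Fermat quintic, which is finite over its center \cite{Liu}. We make no assumption about the center of $A$.

The induction on rank in \S\ref{sec.Bog} is modelled on Langer's \cite{Lan}, but we cannot restrict sheaves to a hyperplane as he does. In \S\ref{sec.Kron} we use the double tilt of Bayer, Macr\`i and Toda \cite{BMT}, at the boundary value of the parameter as in \cite{Li}. Combining it with an exceptional collection is an idea of Macr\`i \cite{Mac}.

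\subsection{The structure of the paper}
In \S\ref{sec.Prelim}, we collect standard facts and prove a lemma about planes. In \S\ref{sec.Bog}, we prove Bogomolov's inequality. In \S\ref{sec.Kron}, we use it to describe fat points by linear algebra. In \S\ref{sec.Hilb} and \S\ref{sec.count}, we prove the two theorems. In \S\ref{sec.examples}, we return to $U_q(\fsl_2)$ and the Sklyanin algebras.

\section{Preliminary notions}\label{sec.Prelim}

Let $A$ be a quantum $\PP^3$, with generators $V=A_1$ and relations $R\subseteq V\otimes V$. It is an Artin-Schelter regular domain of global dimension four \cite{Lev,ATV2}, and $A^\op$ is also a quantum $\PP^3$. If $M$ is a graded module, $M_{[a,b]}$ denotes its subquotient in degrees $a,\dots,b$.

\subsection{The category $\qgr(A)$}
We call its objects {\sf sheaves}, and write $\pi$ for the quotient functor. We put $\cO=\pi A$, $H^i(F)=\Ext^i(\cO,F)$, $h^i=\dim H^i$, and $\Gamma_*F=\bigoplus_{j\in\ZZ}H^0(F(j))$. We use the following standard consequences of our hypotheses \cite{AZ94,Lev,LS93}.

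\subsubsection{}
Each sheaf has a finite resolution by sums of $\cO(j)$'s, and $\cO(j)$ has the same cohomology as on $\PP^3$. Hence $\chi(F(n))$ is a polynomial in $n$; its degree is $\dim F$. By local duality and the Cohen-Macaulay property, $H^i(F(n))=0$ for $i>\dim F$.

Let $r$, $c$, $d$ be the additive functions taking the values $1$, $j$, $j^2/2$ on $\cO(j)$. A sheaf is {\sf torsion} if $r=0$. A torsion sheaf has $c\ge0$, with equality if and only if $\dim\le1$. A sheaf of dimension $\le1$ has $d\ge0$, with equality if and only if $\dim\le0$.

For a non-zero torsion-free sheaf, put
$$
\mu=c/r\qquad\text{and}\qquad\Delta=c^2-2rd .
$$
Semistability refers to $\mu$. Harder-Narasimhan (HN) filtrations exist for the usual reasons.

\subsubsection{}
There is a graded automorphism $\nu$ of $A$ for which Serre duality holds \cite[Appendix A]{DV}:
\begin{equation}\label{eq.Serre}
\Ext^i(F,G)^*\cong\Ext^{3-i}(G,F^\nu(-4)).
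\end{equation}
In particular, $\Ext^i(C,\cO(j))=0$ for $i<3-\dim C$.

\subsubsection{}
The functors $\Ext^i_A(-,A)$ induce functors $\sExt^i(-,\cO)$ from $\qgr(A)$ to $\qgr(A^\op)$. We write $F^*=\sExt^0(F,\cO)$. The sheaf $\sExt^i(F,\cO)$ has dimension $\le3-i$, and vanishes for $i<3-\dim F$.

A torsion-free sheaf $E$ embeds in $E^{**}$, with cokernel of dimension $\le1$, and $c(E^*)=-c(E)$. It is reflexive if and only if
\begin{equation}\label{eq.refl}
\Ext^1(C,E)=0\quad\text{whenever }\dim C\le1 .
\end{equation}
A reflexive $E$ is a second syzygy, so $\dim\sExt^i(E,\cO)\le0$ for $i\ge1$, and $\Delta(E^*)=\Delta(E)$.

\subsubsection{}\label{ss.Beil}
For each $n$, the functor $E\mapsto\bigoplus_{j=n}^{n+3}R\Gamma(E(j))$ is an equivalence from $D^b(\qgr(A))$ to the bounded derived category of finite dimensional graded $A$-modules concentrated in degrees $n,\dots,n+3$ \cite[\S4]{MM}.

\subsection{Koszul complexes}
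Let $\Lambda_i\subseteq V^{\otimes i}$ be the Koszul spaces. Thus $\Lambda_1=V$, $\Lambda_2=R$, $\Lambda_3=V\otimes R\cap R\otimes V$, and $\dim\Lambda_i=\binom4i$. A graded module $M$ has Koszul complexes
\begin{equation}\label{eq.Koszul}
0\to\Lambda_4\otimes M_{j-4}\to\Lambda_3\otimes M_{j-3}\to R\otimes M_{j-2}\to V\otimes M_{j-1}\to M_j\to0 .
\end{equation}
The Gorenstein condition identifies the first two maps with the natural maps $M_{j-4}\to V^*\otimes M_{j-3}\to R^*\otimes M_{j-2}$.

For finite dimensional $M$ and $M'$, the groups $\Ext^i_\gr(M,M')$ are the cohomology of a complex with terms
\begin{equation}\label{eq.C}
C^i(M,M')=\bigoplus_j\Hom(\Lambda_i\otimes M_j,M'_{j+i}).
\end{equation}
Since $A$ is twisted Calabi-Yau \cite[Lem. 1.2]{RRZ},
\begin{equation}\label{eq.CY}
\Ext^i_\gr(M,M')^*\cong\Ext^{4-i}_\gr(M',M^\nu(-4)).
\end{equation}

\subsection{Planes}
For $x\in\PP(V)$, let $P_x=\pi(A/Ax)$. The resolution $0\to\cO(-1)\to\cO\to P_x\to0$ shows that $P_x$ is pure of dimension two, that $\Gamma_*P_x=A/Ax$, and that $H^1(P_x(k))=0$ for all $k$. It also gives
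$$
(r,c,d)(P_x(k))=(0,1,k-\tfrac12)\qquad\text{and}\qquad\sExt^1(P_x(k),\cO)=P_x^\op(1-k).
$$
Every proper quotient of $P_x(k)$ has dimension $\le1$. Hence a non-zero subsheaf has $c=1$ and $d\le k-\frac12$.

\begin{lemma}\label{lem.planes}
Let $T$ be a torsion sheaf and $k\in\ZZ$. For all but finitely many $x\in\PP(V)$:
\begin{enumerate}
\item $P_x(k)$ does not embed in $T$, so $\Hom(P_x(k),T)=0$ if $T$ is pure of dimension two;
\item $\Hom(T,P_x(k))=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The space $H^0(T(-k))$ is finite dimensional, and $\Gamma_*T$ grows more slowly than $A$. So some non-zero $a\in A_j$ annihilates $H^0(T(-k))$. An embedding $P_x(k)\to T$ gives an element of this space with annihilator $Ax$, whence $a\in A_{j-1}x$.

Since $A$ is a domain, the spaces $A_{j-1}x$ form a subbundle $A_{j-1}\otimes\cO_{\PP(V)}(-1)$ of the trivial bundle with fiber $A_j$. The set of $x$ with $a\in A_{j-1}x$ is therefore closed. It contains no curve, because that subbundle has no non-zero section over an integral projective curve. So it is finite.

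(2) A non-zero map $T\to P_x(k)$ has a torsion kernel and a cokernel of dimension $\le1$. It therefore induces an embedding $P_x^\op(1-k)\to\sExt^1(T,\cO)$. Apply (1) to $A^\op$.
\end{proof}

\begin{lemma}\label{lem.tf}
If $E$ is reflexive and $0\to E\to E'\to P_x(k)\to0$ does not split, then $E'$ is torsion-free.
\end{lemma}
\begin{proof}
A non-zero torsion subsheaf $J\subseteq E'$ embeds in $P_x(k)$, and the sequence splits over $J$. Its class then comes from $\Ext^1(P_x(k)/J,E)$, which is zero by \eqref{eq.refl}.
\end{proof}

\section{Bogomolov's inequality in $\Projnc(A)$}\label{sec.Bog}

\begin{theorem}\label{thm.Bog}
Every semistable torsion-free sheaf has $\Delta\ge0$.
\end{theorem}
\begin{proof}
Suppose not, and let $r$ be the least rank of a counterexample over $A$ or $A^\op$. Call a sheaf {\sf bad} if it is reflexive and semistable, has rank $r$, and has $\Delta<0$. The double dual of a counterexample of rank $r$ is bad, and the dual of a bad sheaf is bad.

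\medskip
{\bf Step 1.} \emph{Let $E'\subseteq E''$ be torsion-free of rank $r$, with $c(E'')=c(E')+1$. If one of them is semistable and the other has $\Delta<1-r$, then both are semistable.}

Suppose $E'$ is semistable of slope $\mu$ and $E''$ is not semistable. The HN factors of $E''$ have ranks $r_i<r$ and slopes $\mu_i\ge\mu$, and $\sum r_i(\mu_i-\mu)=1$. Hence $\sum r_i(\mu_i-\mu)^2\le1$. By the minimality of $r$, $2d(E'')\le\sum r_i\mu_i^2$. Therefore
$$
\Delta(E'')\;\ge\;\Big(\sum r_i\mu_i\Big)^2-r\sum r_i\mu_i^2\;=\;1-r\sum r_i(\mu_i-\mu)^2\;\ge\;1-r .
$$
The other case is the same, with $\mu-\mu_i$ in place of $\mu_i-\mu$.

\medskip
Say that $E$ {\sf descends at level $k$} if $\Hom(E,P_x(k))\ne0$ for infinitely many $x$. Say that it {\sf ascends at level $k$} if $\Ext^1(P_x(k),E)\ne0$ for infinitely many $x$.

\medskip
{\bf Step 2.} \emph{Let $E$ be bad, of slope $\mu$.
\begin{enumerate}
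\item[(a)] If $k\ge\mu-1$, then $E$ descends at level $k$ or ascends at level $k+4$.
\item[(b)] If $E$ descends at level $k\le\mu$, then the kernel $E'$ of any non-zero map $E\to P_x(k)$ is bad and descends at level $k$.
\end{enumerate}}

Resolving $E$ by sums of $\cO(j)$'s gives
$$
\chi(E,P_x(k))=\frac r2(k-\mu+1)(k-\mu+2)-\frac{\Delta(E)}{2r}.
$$
In (a) this is positive, so for each $x$ either $\Hom(E,P_x(k))$ or $\Ext^2(E,P_x(k))$ is non-zero. By \eqref{eq.Serre}, the latter is dual to $\Ext^1(P_{x'}(k+4),E)$, where $x\mapsto x'$ is an automorphism of $\PP(V)$. This proves (a).

In (b), $E'$ is reflexive by \eqref{eq.refl}, and
$$
\Delta(E')\le\Delta(E)+1-r+2r(k-\mu)<1-r .
$$
So $E'$ is bad by Step 1. By Lemma \ref{lem.planes}(2), applied to $E/E'$, the map $\Hom(E,P_y(k))\to\Hom(E',P_y(k))$ is injective for almost all $y$. This proves (b).

\medskip
{\bf Step 3.} \emph{Over $A$ or $A^\op$, some bad sheaf of slope $0$ descends at level $0$ and ascends at level $3$.}

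Let $E$ be bad and apply (a) with $k=\lfloor\mu(E)\rfloor$. Suppose $E$ ascends at level $k+4$. For a non-split extension $E'$ of $P_x(k+4)$ by $E$, Lemma \ref{lem.tf} gives $c(E'^*)\ne c(E^*)$. The connecting map $E^*\to P_x^\op(-k-3)$ is therefore non-zero, so $E^*$ descends at level $-k-3\le\mu(E^*)$.

In either case we have a bad sheaf that descends at a level not exceeding its slope. Each use of (b) lowers the slope by $1/r$. So, after using (b) repeatedly and twisting, we obtain a bad sheaf $E^{0}$ of slope $0$ that descends at level $0$.

Suppose $E^i$ is bad, has slope $-i$, and descends at level $-i$. If it ascends at level $3-i$, then $E^i(i)$ is the sheaf we want. If not, it descends at level $-i-1$ by (a). Using (b) $r$ times then gives a bad $E^{i+1}\subseteq E^i$ of slope $-i-1$ that descends at level $-i-1$. The quotient $E^i/E^{i+1}$ is filtered by $r$ subsheaves of sheaves $P_x(-i-1)$.

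Suppose this continues forever. Since $H^0(E^i(n))=0$ for $i>n$,
$$
h^0(E^0(n))\le r\sum_{i=1}^n\binom{n-i+2}2=r\binom{n+2}3 .
$$
This contradicts the fact that $h^0(E^0(n))=r\binom{n+3}3+O(n)$.

\medskip
{\bf Step 4.} Let $E$ be as in Step 3, so that $d(E)>0$. Fix $n$ with $6n>h^1(E(-1))$.

We construct torsion-free sheaves $E=E_0\subseteq\cdots\subseteq E_n$ with $E_{i+1}/E_i\cong P_{x_i}(3)$. Given $E_i$, the sheaf $E_i^{**}/E$ is zero or pure of dimension two, by \eqref{eq.refl}. By Lemma \ref{lem.planes}(1), the map
$$
\Ext^1(P_x(3),E)\to\Ext^1(P_x(3),E_i^{**})
$$
is injective for almost all $x$. Choose such an $x$ and a non-zero class in the source, and let $E_{i+1}$ be its pushout along $E\to E_i$. This embeds in the pushout along $E\to E_i^{**}$, which is torsion-free by Lemma \ref{lem.tf}. Since $h^0(P_x(2))=6$ and $H^1(P_x(2))=0$,
\begin{equation}\label{eq.sections}
h^0(E_n(-1))\ge6n-h^1(E(-1))>0 .
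\end{equation}

By Lemma \ref{lem.planes}(2), we can choose maps $f_j:E\to P_{y_j}$, $1\le j\le n$, such that $f_j$ is non-zero on $\bigcap_{i<j}\ker f_i$. We have $\Ext^1(P_x(3),P_y)=0$, because $H^0(P_y(-2))=H^1(P_y(-3))=0$. So each $f_j$ extends to $E_n$. Put
$$
E_{ij}=E_i\cap\ker f_1\cap\dots\cap\ker f_j .
$$
Then $E_{i,j-1}/E_{ij}$ is a non-zero subsheaf of $P_{y_j}$. Hence $c(E_{ij})=i-j$ and $d(E_{ij})\ge d(E)+\frac52i+\frac12j$. In the chain
$$
E=E_{00}\subseteq E_{10}\supseteq E_{11}\subseteq E_{21}\supseteq\cdots\supseteq E_{nn},
$$
every term after the first has $\Delta\le1-5r$. By Step 1, $E_{nn}$ is semistable. It has slope $0$, so $H^0(E_{nn}(-1))=0$. But $H^0(P_y(-1))=0$, so $H^0(E_{nn}(-1))=H^0(E_n(-1))$. This contradicts \eqref{eq.sections}.
\end{proof}

\begin{corollary}\label{cor.Bog}
Let $a$ be a non-zero integer and $F$ a torsion-free sheaf whose HN slopes lie between $0$ and $a$. Then $d(F)\le\frac a2c(F)$. If equality holds, each HN factor has slope $0$ or $a$ and has $\Delta=0$.
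\end{corollary}
\begin{proof}
We have $2d(F)\le\sum r_i\mu_i^2\le a\sum r_i\mu_i$.
\end{proof}

\begin{corollary}\label{cor.vanish}
If $F$ is semistable with $c(F)=d(F)=0$, then $\Ext^1(F,\cO(-a))=0$ for all $a\ge1$.
\end{corollary}
\begin{proof}
An extension $G$ of $F$ by $\cO(-a)$ has HN slopes in $[-a,0]$, and equality holds for it in Corollary \ref{cor.Bog}. Since $c(G)=-a$, its first HN factor $G_0$ has $(r,c,d)=(r(F),0,0)$. The map $G_0\to F$ is injective, since otherwise its image would have $c>0$. So $\dim F/G_0\le0$. The extension splits over $G_0$, so its class comes from $\Ext^1(F/G_0,\cO(-a))=0$.
\end{proof}

\section{Fat points and Kronecker modules}\label{sec.Kron}

\subsection{Expanding modules}
A {\sf Kronecker module} is a pair $U=(U_0,U_1)$ of finite dimensional spaces with a map $V\otimes U_0\to U_1$. Put $\delta(U)=\dim U_1-\dim U_0$. Call $U$ {\sf expanding} if $\delta(U')\ge0$ for all submodules $U'$, and {\sf balanced} if also $\delta(U)=0$.

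The dual of a balanced module is balanced. In a balanced module $U_1=VU_0$, and no non-zero element of $U_0$ is killed by $V$. Each $M_{[j,j+1]}$ is a Kronecker module; we call a graded module $M$ balanced on an interval of degrees if these are balanced for all $j,j+1$ in that interval.

\begin{theorem}\label{thm.expand}
Let $M=M_0\oplus M_1\oplus M_2$ be a finite dimensional graded $A$-module. Suppose that $M_{[1,2]}$ is expanding and that no non-zero element of $M_0$ is killed by $V$. Then $M_{[0,1]}$ is expanding.
\end{theorem}

The proof occupies the next two subsections.

\subsection{A tilt of $\qgr(A)$}
Let $\cF$ consist of the torsion-free sheaves whose HN slopes are $\le0$. Let $\cT$ consist of the sheaves whose non-zero torsion-free quotients have $c>0$. This is a torsion pair. Its tilt $\cB$ is the abelian category of complexes $G$ with $\cH^{-1}(G)\in\cF$, $\cH^0(G)\in\cT$, and no other cohomology sheaves.

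On $\cB$ we have $c\ge0$. If $c(G)=0$, then $\cH^{-1}(G)$ is zero or semistable of slope $0$, and $\dim\cH^0(G)\le1$. In that case $d(G)\ge0$, by Theorem \ref{thm.Bog}.

\begin{lemma}\label{lem.B}
The category $\cB$ is noetherian. For $a\ge1$:
\begin{enumerate}
\item every quotient $Q$ of $\cO(a)$ in $\cB$ has $d(Q)\ge\frac a2c(Q)$;
\item every non-zero subobject $G$ of $\cO(-a)[1]$ in $\cB$ has $c(G)>0$ and $d(G)\le-\frac a2c(G)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $G_1\subseteq G_2\subseteq\cdots\subseteq G$. After factoring out some $G_i$, we may assume that $c(G_i)=0$ and $\cH^0(G)=\cH^0(G/G_i)$ for all $i$. We may also assume that the subsheaf $J=\cH^{-1}(G_i)$ of $\cH^{-1}(G)$ is independent of $i$. Then $\cH^{-1}(G/G_i)$ is torsion-free and contains $\cH^{-1}(G)/J$ with quotient of dimension $\le1$. These sheaves form an ascending chain in $(\cH^{-1}(G)/J)^{**}$, which stabilizes. Hence so does the chain $G_i$.

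(1) The kernel of $\cO(a)\to Q$ is a sheaf in $\cT$, and is an extension of a subsheaf of $\cO(a)$ by $\cH^{-1}(Q)$. So it is torsion-free, with HN slopes in $(0,a]$. Apply Corollary \ref{cor.Bog}.

(2) The quotient by $G$ is $F[1]$, where $F\in\cF$ and
$$
0\to\cH^{-1}(G)\to\cO(-a)\to F\to\cH^0(G)\to0
$$
is exact. Since $\cH^0(G)\in\cT$, the sheaf $\cO(-a)$ maps non-trivially to the last HN factor of $F$. So the HN slopes of $F$ lie in $[-a,0]$, and Corollary \ref{cor.Bog} gives the inequality for $d(G)$. If $c(G)=0$, then $\cH^{-1}(G)=0$, so $G$ is a sheaf of dimension $\le1$. Then $\Hom(G,\cO(-a)[1])=0$, which is absurd.
\end{proof}

For $-\frac12\le t<\frac12$, put $\theta_t=d-tc$. Checking on the $\cO(j)$'s, we find
\begin{equation}\label{eq.theta}
\theta_t(E)=(\tfrac12-t)\big(\chi(E(-1))-\chi(E(-2))\big)+(\tfrac12+t)\big(\chi(E(-2))-\chi(E(-3))\big).
\end{equation}
Let $\cT_t\subseteq\cB$ consist of the objects all of whose quotients have $\theta_t>0$ or $c=0$. It is closed under quotients and extensions. Since $\cB$ is noetherian, it is the torsion class of a torsion pair $(\cT_t,\cF_t)$.

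Clearly $\theta_t\ge0$ on $\cT_t$. Also $\theta_t\le0$ on $\cF_t$. Indeed, if an object has a subobject with $\theta_t>0$, then such a subobject with $c$ minimal belongs to $\cT_t$.

Let $\cA_t=\langle\cF_t[1],\cT_t\rangle$ be the tilted heart. Then $\theta_t\ge0$ on $\cA_t$. By Lemma \ref{lem.B}, $\cA_t$ contains $\cO(j)$ and $\cO(j-4)[2]$ for $j=1,2,3$. Hence, by \eqref{eq.Serre},
\begin{equation}\label{eq.amp}
H^i(Y(-j))=0\quad\text{for }Y\in\cA_t,\ \ j\in\{1,2,3\},\ \ i\notin\{0,1\}.
\end{equation}

\begin{lemma}\label{lem.wall}
If $Y\in\cA_{-1/2}$ and $\theta_{-1/2}(Y)=0$, then $H^1(Y(-1))=H^1(Y(-2))=0$.
\end{lemma}
\begin{proof}
Write $\theta=\theta_{-1/2}$, and let $j\in\{1,2\}$. The object $Y$ is an extension of some $T\in\cT_{-1/2}$ by some $G[1]$ with $G\in\cF_{-1/2}$, and $\theta(T)=\theta(G)=0$.

Every quotient of $G$ has $\theta\ge0$. By Lemma \ref{lem.B}(2), every non-zero subobject of $\cO(j-4)[1]$ has $\theta<0$. So $H^2(G(-j))^*=\Hom(G,\cO(j-4)[1])=0$.

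Since $\theta(T)=0$, we have $c(T)=d(T)=0$. Hence $\dim\cH^0(T)\le0$, and $F=\cH^{-1}(T)$ is zero or semistable with $c=d=0$. So $H^1(T(-j))$ is a quotient of $H^2(F(-j))=\Ext^1(F,\cO(j-4))^*$. This vanishes by Corollary \ref{cor.vanish}.
\end{proof}

\subsection{Proof of Theorem \ref{thm.expand}}
The hypotheses pass to submodules, so it suffices to show that $\dim M_0\le\dim M_1$. Shift $M$ into degrees $-3,-2,-1$. By \S\ref{ss.Beil}, there is $E\in D^b(\qgr(A))$ such that $\bigoplus_{j=1}^3R\Gamma(E(-j))\cong M$.

Let $Y_t^p$ be the cohomology objects of $E$ with respect to $\cA_t$. By \eqref{eq.amp}, for $j=1,2,3$ there are exact sequences
$$
0\to H^1(Y_t^{p-1}(-j))\to H^p(E(-j))\to H^0(Y_t^p(-j))\to0 .
$$
Thus $M^t=\bigoplus_{j=1}^3H^1(Y_t^{-1}(-j))$ is a submodule of $M$, with quotient $\bigoplus_{j=1}^3H^0(Y_t^0(-j))$. All the other groups $H^i(Y_t^p(-j))$ vanish.

The submodule $M^t$ is the image of the map on $H^0$ induced by $\tau^t_{\le-1}E\to E$, where $\tau^t$ is truncation with respect to $\cA_t$. Since $\cT_t\subseteq\cT_{-1/2}$, that map factors through $\tau^{-1/2}_{\le-1}E$. Hence $M^t\subseteq M^{-1/2}$.

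By \eqref{eq.theta} and the hypothesis on $M$,
$$
0\le\theta_{-1/2}(Y^{-1}_{-1/2})=-\delta\big(M^{-1/2}_{[-2,-1]}\big)\le0 .
$$
By Lemma \ref{lem.wall}, $M^{-1/2}$ is concentrated in degree $-3$. It is therefore killed by $V$, and so is zero. Thus $M^t=0$ for every $t$, and
$$
0\le\theta_t(Y_t^0)=(\tfrac12-t)(\dim M_{-1}-\dim M_{-2})+(\tfrac12+t)(\dim M_{-2}-\dim M_{-3}).
$$
Now let $t$ tend to $\frac12$. \qed

\subsection{Sheaves of dimension zero}

\begin{corollary}\label{cor.expand}
Let $M$ be a graded module with finite dimensional components.
\begin{enumerate}
\item Suppose $M_{[2,3]}$ is expanding. Let $T_1=\{u\in M_1\mid Vu=0\}$ and $T_0=\{u\in M_0\mid Vu\subseteq T_1\}$. Then $(M_1/T_1,M_2)$ and $M_{[0,1]}/T$ are expanding.
\item If $M_{[0,1]}$ is balanced and $M_2=VM_1$, then $\dim M_2\le\dim M_1$. If equality holds, $M_{[1,2]}$ is balanced.
\item If no non-zero element of $M$ is killed by $V$, then every $M_{[j,j+1]}$ is expanding.
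\end{enumerate}
\end{corollary}
\begin{proof}
For (1), apply Theorem \ref{thm.expand} twice. For (2), apply it to the $A^\op$-module $M_{[0,2]}^*$.

For (3), suppose $U\subseteq M_j$ has $\dim VU<\dim U$. The theorem, applied to $U\oplus VU\oplus V^2U$, gives $U'\subseteq VU$ with $\dim VU'<\dim U'$. Since $\dim U'<\dim U$, this cannot be repeated indefinitely.
\end{proof}

\begin{proposition}\label{prop.zero}
\leavevmode
\begin{enumerate}
\item A module that is balanced on $[0,2]$ extends uniquely from these degrees to a module that is balanced on $\ZZ$. The Koszul complexes \eqref{eq.Koszul} of the extension are exact. The same holds for families of modules whose components are vector bundles.
\item $\Gamma_*$ is an equivalence from sheaves of dimension $\le0$ to modules balanced on $\ZZ$.
\item If $\dim Z\le0$, then $Z'\mapsto(\Gamma_*Z')_{[2,3]}$ is a bijection from subsheaves of $Z$ to balanced submodules of $(\Gamma_*Z)_{[2,3]}$.
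\end{enumerate}
\end{proposition}
\begin{proof}
(1) Let $M_0$, $M_1$, $M_2$ have dimension $m$. Define
$$
M_{-1}=\ker(V^*\otimes M_0\to R^*\otimes M_1),\qquad M_3=\coker(R\otimes M_1\to V\otimes M_2).
$$
Both have dimension $\le m$, by Theorem \ref{thm.expand} and Corollary \ref{cor.expand}(2). The complex \eqref{eq.Koszul} with $j=3$ is exact except possibly at $R\otimes M_1$. Its homology there has dimension
$$
\dim M_{-1}-4m+6m-4m+\dim M_3\le0 .
$$
So the complex is exact, and $\dim M_{-1}=\dim M_3=m$. By the same two results, $M$ is balanced on $[-1,3]$. Repeating this gives an extension to $\ZZ$. In any balanced extension, the component of degree $3$ is a quotient of $M_3$ and that of degree $-1$ embeds in $M_{-1}$. Uniqueness follows by comparing dimensions.

In a family, $\Lambda_3\otimes M_0\to R\otimes M_1\to V\otimes M_2$ is a complex of vector bundles that is exact in the middle on every fiber. So $M_{-1}$ and $M_3$ are vector bundles whose formation commutes with base change, and the argument applies again.

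(2) If $\dim Z\le0$, then $h^0(Z(j))=\chi(Z(j))$ is constant. No non-zero element of $\Gamma_*Z$ is killed by $V$, so $\Gamma_*Z$ is balanced by Corollary \ref{cor.expand}(3). Conversely, if $M$ is balanced on $\ZZ$, then $M_{\ge0}$ is generated by $M_0$. The map $M\to\Gamma_*\pi(M_{\ge0})$ is injective, and so is bijective by counting dimensions.

(3) By Corollary \ref{cor.expand}(2),(3) and induction, a balanced submodule of $(\Gamma_*Z)_{[2,3]}$ generates a submodule of $\Gamma_*Z$ that is balanced on $[2,\infty)$. Applying $\pi$ to it gives the inverse map.
\end{proof}

From now on we identify a sheaf $Z$ of dimension zero with $\Gamma_*Z$, and write $Z_j$ for its components.

\section{The Hilbert schemes of points in $\Projnc(A)$}\label{sec.Hilb}

Fix $m\ge1$. A point of $\Hilb^m$ with values in a scheme $B$ is an isomorphism class of pairs $(Z,v)$. Here $Z$ is a graded $A\otimes\cO_B$-module whose components are vector bundles of rank $m$ and whose fibers are balanced on $\ZZ$. The section $v$ of $Z_3$ is required to give an epimorphism $\cO(-3)\to Z$ in each fiber. Up to a harmless twist by $3$, this is the usual Hilbert functor \cite{AZ01}.

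\subsection{The variety $X_m$}
Consider representations $N=(N_0,N_1,N_2,N_3)$ of the quiver whose arrows are maps $\rho:V\otimes N_j\to N_{j+1}$, with dimension vector $(m,m,m,m-1)$. No relations are imposed. We require:
\begin{enumerate}
\item[(S1)] $N_{[0,1]}$ is balanced;
\item[(S2)] every proper submodule of $N_{[2,3]}$ has $\delta\ge0$, or equivalently, every non-zero quotient has $\delta<0$;
\item[(S3)] no non-zero balanced submodule $T\subseteq N_{[0,1]}$ has $VT_1=0$.
\end{enumerate}

\begin{lemma}\label{lem.X}
These representations have a fine moduli space $X_m$, which is smooth and projective of dimension $8m^2-2m$.
\end{lemma}
\begin{proof}
For a subrepresentation of dimension $(n_0,\dots,n_3)$, put
$$
\vartheta=(m+1)\big[(n_1-n_0)+(mn_3-(m-1)n_2)\big]+(n_2-n_1).
$$
This vanishes on $N$. When the square bracket is non-zero, it determines the sign of $\vartheta$.

Suppose $\vartheta\ge0$ on all subrepresentations. Testing on those of the forms $(*,*,N_2,N_3)$, $(0,0,*,*)$ and $(*,*,0,0)$ gives (S1), (S2) and (S3) respectively.

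Conversely, (S1) and (S2) make the bracket non-negative. It vanishes only when $n_0=n_1$ and $(n_2,n_3)$ is $(0,0)$ or $(m,m-1)$. With (S3), this gives $\vartheta>0$ on every non-zero proper subrepresentation.

So our conditions are equivalent to both $\vartheta$-semistability and $\vartheta$-stability. The quiver has no oriented cycles and the dimension vector is indivisible, so King's results \cite[\S\S4--5]{King} give a smooth projective fine moduli space. Its dimension is $1+4(3m^2-m)-(3m^2+(m-1)^2)$.
\end{proof}

We also write $N_j$ for the tautological bundles on $X_m$. Define bundles $C^i=C^i(N,N)$ by the formula \eqref{eq.C}. In $K^0(X_m)$, the tangent bundle is $1-C^0+C^1$. The relations of $A$ give a section
$$
\sigma=\rho\circ(1\otimes\rho)\quad\text{of}\quad C^2=\Hom(R\otimes N_0,N_2)\oplus\Hom(R\otimes N_1,N_3).
$$
Its zero scheme parametrizes those $N$ that are $A$-modules.

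\begin{proposition}\label{prop.Hilb}
The map $(Z,v)\mapsto Z_{[0,3]}/\cO_Bv$ is an isomorphism from $\Hilb^m$ to the zero scheme of $\sigma$.
\end{proposition}
\begin{proof}
Let $Z$ be balanced on $\ZZ$, let $0\ne v\in Z_3$, and let $N=Z_{[0,3]}/\CC v$. Then (S1) and (S3) hold. Condition (S2) says that $v$ lies in no proper balanced submodule of $Z_{[2,3]}$. By Proposition \ref{prop.zero}(3), this says that $v:\cO(-3)\to Z$ is an epimorphism.

Now let $N\in X_m$ be an $A$-module. We claim that $N_2=VN_1$. If not, $(VN_1,N_3)$ is expanding by (S2), and we apply Corollary \ref{cor.expand}(1) to $(N_0,N_1,VN_1,N_3)$. Since $N_{[0,1]}/T$ is expanding, $T$ is balanced, so $T=0$ by (S3). Then $(N_1,VN_1)$ is expanding, although $\dim VN_1<m$. This proves the claim. By Corollary \ref{cor.expand}(2), $N$ is balanced on $[0,2]$.

Given a family of such $N$, let $Z$ be the extension of $N_{[0,2]}$ provided by Proposition \ref{prop.zero}(1). There is a canonical map $Z_3\to N_3$, which is surjective by (S2). Its kernel is a line bundle. Families parametrized by $X_m$ are taken up to tensoring with a line bundle, so we may trivialize this kernel by a section $v$. This is the inverse construction.
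\end{proof}

\subsection{The syzygies are everywhere independent}
The bundle $C^3$ is $\Hom(\Lambda_3\otimes N_0,N_3)$. Define
$$
\phi:C^2\to C^3,\qquad\phi(f_0,f_1)=\rho\circ(1\otimes f_0)-f_1\circ(1\otimes\rho),
$$
using the inclusions of $\Lambda_3$ in $V\otimes R$ and in $R\otimes V$. Then $\phi(\sigma)=0$.

\begin{proposition}\label{prop.surj}
The map $\phi$ is surjective at every point of $X_m$.
\end{proposition}
\begin{proof}
Let $N\in X_m$, and put $N'=N_{[0,1]}$ and $N''=N_{[2,3]}$. These are $A$-modules, whether or not $N$ is. At this point, $\phi$ is up to signs the last differential $C^2(N',N'')\to C^3(N',N'')$. By \eqref{eq.CY},
$$
(\coker\phi)^*=\Ext^3_\gr(N',N'')^*\cong\Ext^1_\gr(N'',N'^\nu(-4)).
$$
An element of this group is given by a module $M$ in degrees $2,\dots,5$, with $M_{[2,3]}=N''$ and $M_{[4,5]}=N'^\nu(-4)$. The latter is balanced. By Corollary \ref{cor.expand}(1), shifted by two, $N''/T$ is expanding. By (S2), it is zero. Hence $VM_3=0$, and the extension splits.
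\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.virtual}(1)]
By Proposition \ref{prop.surj}, $\cK=\ker\phi$ is a vector bundle. Its rank is
$$
6(2m^2-m)-4m(m-1)=8m^2-2m .
$$
It contains $\sigma$, whose zero scheme is $\Hilb^m$ by Proposition \ref{prop.Hilb}.
\end{proof}

\section{Twenty fat points}\label{sec.count}

\subsection{The virtual count}
For families of modules $M$ and $M'$ in degrees $0,\dots,3$, put $\chi(M,M')=\sum(-1)^i[C^i(M,M')]$. For modules in all degrees, we truncate to $[0,3]$ first. On $\Hilb^m$, define the class
$$
\Tv=T_{X_m}-\cK=1-\chi(N,N).
$$
Substituting $N=Z_{[0,3]}/\cO v$ and using the exactness of \eqref{eq.Koszul} for $j=3$, we get
\begin{equation}\label{eq.Tvir}
\Tv=Z_3-Z_{-1}^*-\chi(Z,Z).
\end{equation}

Write $\bc$ for the total Chern class. If $Y$ is a closed subscheme of a smooth variety $X$, Fulton's class $\bc_F(Y)=\bc(T_X)\cap s(Y,X)$ does not depend on the embedding \cite[Ex. 4.2.6]{Ful}. For an open and closed subscheme $Y\subseteq\Hilb^m$, put
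\begin{equation}\label{eq.sharp}
\#Y=\deg\big\{\bc(\Tv)^{-1}\cap\bc_F(Y)\big\}_0=\deg\big\{\bc(\cK)\cap s(Y,X_m)\big\}_0 .
\end{equation}
By \cite[Props. 6.1 and 14.1]{Ful}, $\#\Hilb^m=\int_{X_m}\bc(\cK)=\DT_m$.

\begin{proof}[Proof of Theorem \ref{thm.virtual}(2)]
In $K^0(X_m)$,
$$
\cK=6\,N_0^*\otimes N_2+6\,N_1^*\otimes N_3-4\,N_0^*\otimes N_3 .
$$
This does not involve $A$, so neither does $\DT_m$. We may therefore take $A$ to be the polynomial ring.

Then $\Hilb^m$ is Grothendieck's Hilbert scheme. Let $\cI$ be the kernel of the universal map $\cO(-3)\to Z$, and let $p$ be the projection to $\Hilb^m$. We have $Rp_*\cI(j)=N_j[-1]$ for $0\le j\le3$. Beilinson's resolution of the diagonal then gives $[Rp_*R\mathcal Hom(\cI,\cI)]=\chi(N,N)$. So $\Tv$ is the virtual tangent class of the Donaldson-Thomas obstruction theory.

By Siebert's formula \cite[Thm. 4.6]{Sie}, the virtual class of that obstruction theory is $\{\bc(\Tv)^{-1}\cap\bc_F(\Hilb^m)\}_0$. Thus $\DT_m$ is the degree zero Donaldson-Thomas invariant of $\PP^3$.

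For a smooth projective toric threefold $Y$, the generating series of these invariants is
$$
\prod_{m\ge1}(1-(-z)^m)^{-m\int_Y\bc_3(T_Y\otimes K_Y)}
$$
by \cite[\S4]{MNOP}. For $\PP^3$, the integral is $4-24+64-64=-20$.
\end{proof}

\subsection{The contribution of a solitary fat point}

\begin{lemma}\label{lem.spherical}
Let $F$ be a solitary fat point. Then $\Ext^i(F,F)$ is $\CC,0,0,\CC$ for $i=0,1,2,3$. If $F'$ is any other fat point, then $\Ext^i(F,F')=\Ext^i(F',F)=0$ for all $i$.
\end{lemma}
\begin{proof}
By \S\ref{ss.Beil} and \eqref{eq.C}, $\chi(F,F)=(4-12+12-4)e(F)^2=0$. Hence $\dim\Ext^3(F,F)=1+\dim\Ext^2(F,F)$. But $\Ext^3(F,F)^*=\Hom(F,F^\nu(-4))$ has dimension at most one. This proves the first assertion, and shows that $F^\nu(-4)\cong F$. The second now follows from \eqref{eq.Serre}.
\end{proof}

For a set $\Phi$ of solitary fat points, let $\Hilb^m_\Phi\subseteq\Hilb^m$ be the locus where $Z$ has no composition factor in $\Phi$. Let $\Hilb_\Phi^0$ be a point.

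\begin{proposition}\label{prop.factor}
There are finitely many solitary fat points of each multiplicity. Each $\Hilb^m_\Phi$ is open and closed in $\Hilb^m$, and
$$
1+\sum_{m\ge1}\DT_mz^m=\Big(\sum_{m\ge0}\#\Hilb^m_\Phi\,z^m\Big)\prod_{F\in\Phi}\big(1-(-z)^{e(F)}\big)^{e(F)}.
$$
\end{proposition}
\begin{proof}
Let $F$ be solitary, of multiplicity $e$. Every sheaf of dimension zero has the form $F^{\oplus a}\oplus Z'$, where $F$ is not a composition factor of $Z'$.

This decomposition holds in families. Indeed, by Lemma \ref{lem.spherical}, the complexes of vector bundles $C^\bullet(F,Z)$ and $C^\bullet(Z,F)$, formed in degrees $[0,3]$, are exact at $C^1$ on every fiber. So $\cW=\Hom(F,Z)$ and $\Hom(Z,F)$ are vector bundles that commute with base change. Composition is a perfect pairing between them, since it is so on fibers. Together with Proposition \ref{prop.zero}(1), this gives a canonical decomposition $Z=(F\otimes\cW)\oplus Z'$.

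The map $v$ is an epimorphism if and only if its two components are. The first component is an epimorphism if and only if the corresponding map $F_3^*\otimes\cO\to\cW$ is surjective. Hence
\begin{equation}\label{eq.decomp}
\Hilb^m=\coprod_a\;\GG_a\times\Hilb^{m-ae}_{\{F\}},
\end{equation}
where $\GG_a$ is the Grassmannian of rank $a$ quotients of $\CC^e$. In particular, $F$ gives a connected component $\PP^{e-1}$ of the projective scheme $\Hilb^e$. This proves the finiteness statement, and it follows that $\Hilb^m_\Phi$ is open and closed.

By Lemma \ref{lem.spherical}, the complexes $C^\bullet$ between the two summands of $Z$ are exact. So the class \eqref{eq.Tvir} is the sum of the corresponding classes on the two factors in \eqref{eq.decomp}. Since $\GG_a$ is smooth, Fulton's class of the product is the product of Fulton's classes. Hence \eqref{eq.sharp} is multiplicative.

On $\GG_a$, the tangent class is $T=e\cW-\cW^*\otimes\cW$. As $\chi(F,F)=0$, we have $\Tv=e\cW-e\cW^*=T-T^*$. Therefore
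$$
\#\GG_a=\int_{\GG_a}\bc(T^*)=(-1)^{a(e-a)}\binom ea,\qquad\text{so}\qquad\sum_a\#\GG_a\,z^{ae}=\big(1-(-z)^e\big)^e .
$$
The decomposition \eqref{eq.decomp} restricts to $\Hilb^m_\Phi$ when $F\notin\Phi$. We may therefore remove the members of $\Phi$ one at a time. Only finitely many of them affect each power of $z$.
\end{proof}

This also completes the proof of Theorem \ref{thm.virtual}.

\begin{proof}[Proof of Theorem \ref{thm.twenty}]
Let $\Phi$ be the set of all solitary fat points, and let $n_m$ be the number that have multiplicity $m$. By Theorem \ref{thm.virtual}(2) and Proposition \ref{prop.factor},
$$
\sum_{m\ge0}\#\Hilb_\Phi^m\,z^m=\prod_{m\ge1}\big(1-(-z)^m\big)^{m(20-n_m)}.
$$
The left-hand side involves only exponents in $\Sigma$, because $\Hilb^m_\Phi$ is empty for $m\notin\Sigma$.

Suppose $m\notin\Sigma$ is minimal with $n_m\ne20$. The earlier factors on the right involve only exponents in $\Sigma$. The coefficient of $z^m$ on the right is therefore $\pm m(20-n_m)\ne0$, a contradiction. So $n_m=20$ for every $m\notin\Sigma$. For such $m$, every fat point of multiplicity $m$ is solitary.
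\end{proof}

\begin{remark}
For a fixed $m$, the argument can be carried out modulo $z^{m+1}$. In defining solitary fat points and $\Sigma$, one then needs to consider only fat points of multiplicity $\le m$. For example, suppose there are no non-split extensions between fat points of multiplicity $\le m$. Then there are exactly twenty of each multiplicity $1,\dots,m$.
\end{remark}

\section{Relation to $U_q(\fsl_2)$ and the Sklyanin algebras}\label{sec.examples}

\subsection{Homogenized quantum $\fsl(2,\CC)$}
Let $S$ be the algebra of \cite{CSW}, with $q$ not a root of unity. It is a quantum $\PP^3$, being a graded iterated Ore extension on four generators of degree one. It has normal elements $K,K'\in S_1$ such that $KK'$ is central and $S[(KK')^{-1}]_0\cong U_q(\fsl_2)$.

By Fitting's lemma, a sheaf of dimension zero is the direct sum of a part on which $KK'$ is nilpotent and a part on which it is invertible. Since $S[(KK')^{-1}]$ is strongly graded, the sheaves of the second kind form a category equivalent to that of finite dimensional $U_q(\fsl_2)$-modules. That category is semisimple, with two simple objects of each dimension \cite[Chap. 2]{Jan}.

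So the fat points $F(n,\pm)$ of \cite[\S5]{CSW} are solitary. By Proposition \ref{prop.factor}, the sheaves supported on $\{KK'=0\}$ contribute the remaining factor $\prod_m(1-(-z)^m)^{18m}$.

\subsection{Sklyanin algebras}
Let $S'$ be a very general 4-dimensional Sklyanin algebra, with elliptic curve $E$ and translation $\tau$. We recall the following from \cite{LS93,SS93}. The fat points are the points of $E$ together with fat points $F(\omega+k\tau)$ of multiplicity $k+1$, where $\omega\in E[2]$ and $k\ge0$. The pencil of central quadrics annihilates the points of $E$. Each $F(\omega+k\tau)$ is annihilated by exactly one member of the pencil, and these members are distinct.

By Fitting's lemma, a non-split extension between $F(\omega+k\tau)$ and a fat point must therefore be a self-extension. We show that there are none.

The algebra $S$ is a flat degeneration of Sklyanin algebras \cite[\S2]{CSW}. By Lemma \ref{lem.spherical}, $F(k,+)_{[0,3]}$ has $\Ext^1=\Ext^2=0$, so it deforms with the algebra. By Proposition \ref{prop.zero} and semicontinuity, $S'$ has a fat point of multiplicity $k+1$ without self-extensions. This cannot be a point of $E$, so it is one of the four $F(\omega+k\tau)$. These four are permuted transitively by the Heisenberg group of automorphisms of $S'$, which translates $E$ by $E[4]$; see \cite[\S2]{CS17}.

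Hence every $F(\omega+k\tau)$ is solitary, and $E$ contributes $\prod_m(1-(-z)^m)^{16m}$.

\subsection{Exotic elliptic algebras}
Let $G=(\ZZ/2)^2$, and let $\widetilde S=(S'\otimes M_2(\CC))^G$ be the cocycle twist of $S'$ studied in \cite{CS15,CS17,Dav}. It is a quantum $\PP^3$. Sheaves over $\widetilde S$ are the same as sheaves over $S'$ with a projective $G$-equivariant structure. Forgetting that structure doubles multiplicities, and $\Ext$ over $\widetilde S$ is the $G$-invariant part of $\Ext$ over $S'$.

Over $S'$, a fat point of $\widetilde S$ becomes a direct sum of copies of the fat points in one $G$-orbit, each occurring equally often. If the orbit does not lie in $E$, then the fat point is solitary, by the previous subsection. If the orbit lies in $E$, it has four elements, because $G$ acts on $E$ as $E[2]$. The fat point then has even multiplicity.

Thus $\Sigma\subseteq2\NN$, and Theorem \ref{thm.twenty} shows that $\widetilde S$ has exactly twenty fat points of every odd multiplicity. The twenty points of multiplicity one were found by explicit calculation in \cite[Thm. 9.3]{CS15}.

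\end{document}
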